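\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\AQ}{AQ}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}

\title{Finite Tate Constructions and Quillen's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quillen conjectured that if the cotangent complex of a homomorphism of Noetherian rings has finite flat dimension, then that dimension is at most 2. We prove the conjecture in positive characteristic. For homomorphisms essentially of finite type we also prove it in mixed characteristic, and in characteristic 0 when the target is reduced.
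\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Tate's Construction}
Let $(R,\mm,k)$ be a Noetherian local ring and let $S=R/I$. Tate \cite{Ta} built an $R$-free resolution of $S$ by adjoining variables, degree by degree, to kill homology. The first step gives the Koszul complex $\KK$ on a minimal set of generators of $I$. The second adjoins a divided power variable for each of the $c$ minimal generators of $H_1(\KK)$. It gives the total complex $\FF$ of a double complex with rows $\D_j(R^c)\otimes \KK$, where $\D_j$ is the $j$-th divided power. Tate found that no further step is needed when:
\medbreak
\noindent *)\quad $R$ and $S$ are the quotients of a local ring $Q$ by two nested ideals, each generated by a regular sequence.
\medskip

\noindent In this situation, with $Q$ Gorenstein, Eisenbud and Schreyer \cite{ES} joined $\FF$ to its dual by a map made of minors. They obtained the whole doubly infinite Tate resolution of $S$, and with it the maximal Cohen-Macaulay approximation of $S$. These closed formulas exist because the construction stops. We ask whether it can stop at any step later than the second.

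The question is best posed with Andr\'e-Quillen homology \cite{An,Qu}. We write $\AQ_n(S|R;M)$ for the $n$-th homology of $L_{S/R}\otimes^{\mathbf L}_S M$, where $L_{S/R}$ is the cotangent complex. The number
$$
e_n=\dim_k \AQ_n(S|R;k)
$$
counts the variables of degree $n$ in the simplicial form of Tate's construction. When $\chr k=0$ it also counts them in the original form. The ideal $I$ is a \emph{quasi-complete intersection} if $e_n=0$ for all $n\geq 3$; see \cite{AHS}. By a theorem of Blanco, Majadas and Rodicio \cite{BMR}, this holds if and only if $H_1(\KK)$ is a free $S$-module and $H_*(\KK)$ is its exterior algebra. In that case $\FF$ is a resolution of $S$.

\subsection*{Quillen's Conjecture}
Quillen \cite[Conjecture 5.6]{Qu} predicted that for a homomorphism $R\to S$ of Noetherian rings
$$
\AQ_n(S|R;-)=0 \text{ for } n\gg0\quad\Longrightarrow\quad \AQ_n(S|R;-)=0 \text{ for } n\geq 3 .
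$$
He stated this for maps of finite type; the general form is in \cite{Av2}.

When $S$ has finite flat dimension over $R$, the conjecture was proved by Avramov and Halperin \cite{AH} in characteristic 0 and by Avramov \cite{Av2} in general. Briggs and Iyengar \cite{BI} later strengthened that result. The conjecture is also known when $R$ or $S$ is locally a complete intersection \cite{Av2}, for algebra retracts (Avramov and Iyengar \cite{AI}), and when $R$ is Cohen-Macaulay of characteristic 2 (Turner \cite{Tu2}). Our main result is the following.

\begin{theorem}\label{main}
Let $(R,\mm,k)$ be a Noetherian local ring, let $S=R/I$, and suppose that $\AQ_n(S|R;k)=0$ for $n\gg 0$. Then $I$ is a quasi-complete intersection in each of the following cases:
\begin{enumerate}
\item[(a)] $k$ has positive characteristic;
\item[(b)] $S_\qq$ is a complete intersection for at least one prime $\qq$ of $S$, as happens when $S$ is reduced;
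\item[(c)] $R$ is Cohen-Macaulay, and $R\to S$ is the localization at the irrelevant ideal of a surjection of positively graded $k$-algebras.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{global}
Quillen's conjecture holds for a homomorphism $R\to S$ of Noetherian rings in each of the following cases:
\begin{enumerate}
\item[(i)] $S$ has nonzero characteristic;
\item[(ii)] the map is essentially of finite type, $\Spec S$ is connected, and $S$ is not a $\QQ$-algebra;
\item[(iii)] the map is essentially of finite type, $\Spec S$ is connected, and $S$ is a complete intersection at some prime.
\end{enumerate}
\end{corollary}

Thus the conjecture is true for every map between finitely generated commutative rings, and for every map between reduced varieties over any field. We do not settle the case of a $\QQ$-algebra $S$ that is nowhere a complete intersection, except under hypothesis (c). Theorem~\ref{defect} reduces that case to Artinian $S$, and a remark in Section~\ref{zero} relates it to the rigidity of $\Tor$.

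We prove (a) in Section~\ref{positive}, and (b) and (c) in Section~\ref{zero}. Section~\ref{consequences} deduces Corollary~\ref{global} and returns to Tate resolutions. The proof of (a) compares the growth of the homology of Eilenberg-MacLane spaces. That method is due to Serre \cite{Se1}, and was brought to this subject by Avramov \cite{Av2} and Turner \cite{Tu1}. The new step is to apply it to the attaching map of the last variable, and to use the coherence of divided power algebras to show that this map has a large image.

\begin{example}
Here is an outline of the first case of (a). Suppose that $\chr k=p$, that $e_3=1$, and that $e_n=0$ for $n>3$. The last variable kills a homology class $y$ of degree 2, and by minimality $y$ comes from the Koszul complex. In a simplicial ring $y$ has divided powers. Since the Koszul complex is bounded, $\gamma_{p^j}(y)=0$ for large $j$.

On the other hand, killing $y$ amounts to a derived tensor product with $k$ over the divided power algebra
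$$
k\langle y\rangle=\bigotimes_{j\geq 0} k[y_j]/(y_j^p),\qquad y_j=\gamma_{p^j}(y).
$$
The result can be bounded only if almost all the $y_j$ act freely. This is a contradiction.

For a last variable of degree $s>3$, the Koszul complex is replaced by the part of the resolution generated in degrees $\leq s-2$. That part need not be bounded, but it grows too slowly to carry the operations on $y$.
\end{example}

\section{Bounded simplicial algebras in positive characteristic}\label{positive}

In this section ``algebra'' means simplicial commutative algebra over a field $k$, and all tensor products are derived. An algebra $C$ is \emph{connected} if $\pi_0C=k$. For a graded vector space $M$ we write $H_M(t)=\sum_i(\dim_k M_i)t^i$, and we abbreviate $H_{\pi_*C}$ to $H_C$. The symbol $\preccurlyeq$ denotes coefficientwise inequality.

Part (a) of Theorem~\ref{main} will follow from a statement about such algebras.

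\begin{theorem}\label{bounded}
Suppose that $\chr k=p>0$. Let $A\to B$ be a map of connected algebras such that $\pi_*A$ and $\pi_*B$ have finite total dimension. If $\AQ_n(B|A;k)=0$ for $n\gg0$, then $\AQ_n(B|A;k)=0$ for $n\geq3$.
\end{theorem}

\noindent{\bf Remark:} This is false in characteristic 0, as one sees by taking $A=k$ and $B$ an exterior algebra on a generator of degree 3.
\medskip

Let $\Sym(V[n])$ denote the free algebra on a vector space $V$ placed in degree $n\geq1$. Homotopy classes of maps $\Sym(V[n])\to C$ correspond to linear maps $V\to\pi_nC$. We put
$$
\vartheta_n(t)=H_{\Sym(k[n])}(t).
$$
For a map $C\to C'$ we write $C'/C$ for the mapping cone of the underlying map of complexes.

Besides base change and the Jacobi-Zariski sequence, we use the \emph{Hurewicz theorem} (see \cite[Proposition 25.3.6.1]{Lu}). It says that for a map $C\to C'$ of connected algebras, $\pi_*(C'/C)$ and $\AQ_*(C'|C;k)$ vanish in the same initial range of degrees, and are naturally isomorphic in the first degree after that range.

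The first lemma is the simplicial form of Tate's construction. The point for us is the factorization in part (1).

\begin{lemma}\label{cells}
Let $A\to B$ be a map of connected algebras whose homotopy is finite-dimensional in each degree, and set $e_n=\dim_k\AQ_n(B|A;k)$. The $e_n$ are finite, and there is a factorization $A=A_0\to A_1\to\cdots\to B$ through connected algebras with the following properties.
\begin{enumerate}
\item For $n\geq2$ we have $A_n\simeq k\otimes_{P_n}A_{n-1}$, for a map
$$
P_n=\Sym(k^{e_n}[n-1])\longrightarrow A_{n-1}
$$
that factors up to homotopy through $A_{n-2}$.
\item $H_{A_n}\preccurlyeq H_A\cdot\prod_{i=1}^n\vartheta_i^{e_i}$.
\item If $e_i=0$ for all $i>n$, then $A_n\to B$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $A_n$ inductively so that (2) holds, $\AQ_i(B|A_n;k)=0$ for $i\leq n$, and $\AQ_i(B|A;k)\cong \AQ_i(B|A_n;k)$ for $i>n$. These conditions hold for $A_0=A$. Given $A_{n-1}$, the Hurewicz theorem shows that
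$$
V:=\pi_n(B/A_{n-1})\cong \AQ_n(B|A_{n-1};k)\cong\AQ_n(B|A;k).
$$
The left side is finite-dimensional, so $e_n$ is finite.

Represent each element of a basis of $V$ by a cycle of degree $n-1$ in $A_{n-1}$, together with a chain in $B$ that bounds its image. Form $A_n$ by freely adjoining variables of degree $n$ that bound these cycles, and map the variables to the chosen chains. For $n=1$ the cycles are already boundaries, so $A_1$ is connected. For $n\geq 2$ we have $A_n\simeq k\otimes_{P_n}A_{n-1}$, where $P_n\to A_{n-1}$ corresponds to the boundary map $V\to\pi_{n-1}A_{n-1}$.

For all $n\geq1$ we have $k\otimes_{A_{n-1}}A_n\simeq\Sym(V[n])$. Thus $\AQ_*(A_n|A_{n-1};k)$ is $V$ in degree $n$ and zero in other degrees. By the Hurewicz theorem and the construction,
\begin{equation}\label{iso}
\pi_n(A_n/A_{n-1})\longrightarrow \pi_n(B/A_{n-1})\quad\text{is an isomorphism,}
\end{equation}
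and so is $\AQ_n(A_n|A_{n-1};k)\to\AQ_n(B|A_{n-1};k)$. The Jacobi-Zariski sequence of $A_{n-1}\to A_n\to B$ now gives the required statements about $\AQ_*(B|A_n;k)$.

The Postnikov filtration of $A_{n-1}$ induces a filtration of $A_n$ with layers
$$
(\pi_iA_{n-1})[i]\otimes_k\Sym(V[n]).
$$
Hence $H_{A_n}\preccurlyeq H_{A_{n-1}}\vartheta_n^{e_n}$. This proves (2) and completes the induction. Part (3) follows from the Hurewicz theorem.

It remains to factor $P_n\to A_{n-1}$. Consider the exact sequence
$$
V=\pi_n(B/A_{n-1})\to\pi_{n-1}(A_{n-1}/A_{n-2})\to\pi_{n-1}(B/A_{n-2}).
$$
The second map is injective by \eqref{iso} for $n-1$, so the first is zero. Therefore the boundary map $V\to\pi_{n-1}A_{n-1}$ lifts to $\pi_{n-1}A_{n-2}$. Since $P_n$ is free, this lift gives the factorization.
\end{proof}

The estimate in the next lemma is due, in sharper form, to Serre \cite{Se1} and Umeda \cite{Um}. We include the short deduction from Cartan's calculation.

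\begin{lemma}\label{growth}
Suppose that $\chr k=p>0$ and $n\geq 1$. The ring $\pi_*\Sym(k[n])$ is a tensor product of finite-dimensional graded algebras. There are constants $a_n,b_n>0$ such that, for all large $N$,
$$
a_n(\log N)^{n-1}\leq \log\vartheta_n(e^{-1/N})\leq b_n(\log N)^{n-1}.
$$
\end{lemma}

\begin{proof}
By the Dold-Thom theorem \cite{DT}, $\pi_*\Sym(k[n])$ is the Pontryagin ring $H_*(K(\ZZ,n);k)$. Cartan \cite{Ca} showed that this ring is a tensor product of algebras $k[x]/(x^h)$, with $h=2$ if $\deg x$ is odd and $h=p$ if $\deg x$ is even. For $n=1$ there is one generator $x$, of degree 1. The generators for $n+1$ are obtained by replacing each generator for $n$, of degree $d$ say, by generators of degrees
$$
\begin{cases}
p^j(d+1),\quad j\geq0, &\text{if $d$ is odd or $p=2$;}\\
d+1\ \text{ and }\ p^j(pd+2),\quad j\geq0, &\text{otherwise.}
\end{cases}
$$
Let $g_n(N)$ be the number of generators of degree at most $N$. The recursion gives
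$$
(\tfrac12\log_pN-2)\,g_n(\sqrt N)\leq g_{n+1}(N)\leq(\log_pN+2)\,g_n(N).
$$
By induction, for large $N$ the number $g_n(N)$ lies between two positive multiples of $(\log N)^{n-1}$.

For $0<t<1$, a generator of degree $d$ contributes between $\log(1+t^d)$ and $pt^d$ to $\log\vartheta_n(t)$. Thus
$$
g_n(N)\log(1+e^{-1})\leq\log\vartheta_n(e^{-1/N})\leq p\sum_{j\geq0}e^{-j}g_n\bigl((j+1)N\bigr),
$$
and the estimate follows.
\end{proof}

\begin{lemma}\label{image}
Suppose that $\chr k=p>0$. Let $P=\Sym(k^m[n])$ with $n\geq1$, and let $P\to C$ be a map of connected algebras such that $\pi_*(k\otimes_PC)$ has finite total dimension. Let $M$ be the image of $\pi_*P\to\pi_*C$. There is a constant $\epsilon>0$ such that
$$
H_M(t)\geq\epsilon\,\vartheta_n(t)^m\qquad\text{for } 0<t<1 .
$$
\end{lemma}

\begin{proof}
Put $E=\pi_*P$. By Lemma~\ref{growth}, every finite subset of $E$ lies in a finite-dimensional subalgebra $E'$ for which there is a decomposition $E=E'\otimes_kE''$. As $E$ is free over each such $E'$, the ring $E$ is coherent. Thus the finitely presented graded $E$-modules are closed under kernels, cokernels and extensions.

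We claim that $\pi_*W$ is finitely presented over $E$ whenever $W$ is a $P$-module with homotopy bounded below and $\dim_k\pi_*(k\otimes_PW)<\infty$. We use induction on this dimension. If $\pi_*W\neq0$, let $i$ be the least degree in which it is nonzero, so that $\pi_iW=\pi_i(k\otimes_PW)$. A nonzero element of $\pi_iW$ gives a map $P[i]\to W$. Its cone $W'$ satisfies
$$
\dim_k\pi_*(k\otimes_PW')=\dim_k\pi_*(k\otimes_PW)-1.
$$
By induction $\pi_*W'$ is finitely presented. The long exact homotopy sequence shows that $\pi_*W$ is too.

Taking $W=C$, we see that the kernel of $E\to\pi_*C$ is a finitely generated ideal. Its generators have positive degree, so they lie in the maximal ideal $E'_+$ of some $E'$ as above. Hence $M$ maps onto $E/E'_+E\cong E''$. For $0<t<1$ we get
$$
H_M(t)\geq H_{E''}(t)=\frac{\vartheta_n(t)^m}{H_{E'}(t)}\geq\frac{\vartheta_n(t)^m}{\dim_kE'}. \qedhere
$$
\end{proof}

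\begin{proof}[Proof of Theorem~\ref{bounded}]
We use the notation of Lemma~\ref{cells}. Suppose that the largest $s$ with $e_s\neq0$ is at least 3. Then
$$
k\otimes_{P_s}A_{s-1}\simeq A_s\simeq B
$$
has finite-dimensional homotopy, so Lemma~\ref{image} applies to $P_s\to A_{s-1}$. This map factors through $A_{s-2}$, so the image $M$ of $\pi_*P_s$ is a subquotient of $\pi_*A_{s-2}$. For $0<t<1$ we obtain
$$
\epsilon\,\vartheta_{s-1}(t)^{e_s}\leq H_M(t)\leq H_{A_{s-2}}(t)\leq(\dim_k\pi_*A)\prod_{i=1}^{s-2}\vartheta_i(t)^{e_i}.
$$
Put $t=e^{-1/N}$ and take logarithms. By Lemma~\ref{growth}, for large $N$ the left side is at least a positive multiple of $(\log N)^{s-2}$, while the right side is $O((\log N)^{s-3})$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
By flat base change we may assume that $R$ is complete, and hence a quotient of a regular local ring $Q$. Put
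$$
A=k\otimes^{\mathbf L}_QR,\qquad B=k\otimes^{\mathbf L}_QS.
$$
These are connected simplicial $k$-algebras. Their homotopy groups $\Tor^Q_*(k,R)$ and $\Tor^Q_*(k,S)$ have finite total dimension. Since $B\simeq A\otimes_R^{\mathbf L}S$, base change gives $\AQ_n(B|A;k)\cong\AQ_n(S|R;k)$. Now apply Theorem~\ref{bounded}.
\end{proof}

\section{The case of characteristic zero}\label{zero}

Throughout this section we use the following {\bf NOTATION}. The residue field $k$ of $R$ has characteristic 0, the ring $S$ is $R/I$, and $e_n=\dim_k\AQ_n(S|R;k)$ vanishes for $n\gg0$. We put
$$
v=e_1-e_2+e_3-\cdots.
$$
Let $T=R[X]$ be the minimal model of $S$. This is a DG algebra resolution of $S$ that is free as a graded commutative $R$-algebra on a set $X=\bigcup_{n\geq1} X_n$ of variables. With $T_n=R[X_1,\dots,X_n]$, the boundaries of the variables in $X_1$ minimally generate $I$. For $n\geq2$ the boundaries of those in $X_n$ minimally generate $H_{n-1}(T_{n-1})$. In particular $T_1=\KK$.

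In characteristic 0 the free $S$-modules on the sets $X_n$ form a minimal free resolution of $L_{S/R}$ (see \cite{Qu,AH}). Thus $X_n$ has $e_n$ elements, and $X$ is finite. The ideal $I$ is a quasi-complete intersection exactly when $T_2$ has no homology in positive degrees.

\begin{theorem}\label{defect}
Each $T_n$ with $n\geq 1$ has bounded homology. If $t_n$ is the largest degree in which $H_*(T_n)\neq0$, then
$$
v-\grade I=\sum_{i\geq1}\frac{2\,t_{2i}}{4i^2-1}.
$$
Hence $\grade I\leq v$, with equality if and only if $I$ is a quasi-complete intersection. Neither $v$ nor $\grade I$ changes when $R$ is localized at a prime containing $I$.
\end{theorem}

The proof removes the variables one at a time and follows the top homology, much as in the formula for the formal dimension of an elliptic space in rational homotopy theory. To remove variables of odd degree we need a lemma.

\begin{lemma}\label{nil}
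For every $x\in X$ of degree at least 2, the boundary $\partial x$ lies in the ideal of $T$ generated by $\mm$ and $X_1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{nil}]
We use the homotopy Lie algebra $\pi^*(R)$, a positively graded Lie algebra that depends contravariantly on $R$ \cite[\S10]{Av1}. In characteristic 0, $\pi^n(R)$ is naturally dual to $\AQ_n(k|R;k)$. Avramov and Halperin \cite{AH} proved that the center of the homotopy Lie algebra of any local ring is concentrated in degrees 1 and 2.

Let $\mathfrak a$ be the kernel of $\pi^*(S)\to\pi^*(R)$. The Jacobi-Zariski sequence of $R\to S\to k$ shows that $\mathfrak a^{n+1}$ is dual to the kernel of
\begin{equation}\label{inj}
\AQ_n(S|R;k)\longrightarrow\AQ_n(k|R;k).
\end{equation}
Thus $\mathfrak a$ is a graded ideal that vanishes in large degrees. If it is nonzero, its component of highest degree is central, and so has degree at most 2. It follows that \eqref{inj} is injective for $n\geq2$.

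Let $G=R[Z]$ be the minimal model of $k$ over $R$. By Gulliksen \cite{Gu1} it is a minimal free resolution, so $k\otimes_R G$ has zero differential. Lift $S\to k$ to a map of DG $R$-algebras $T\to G$. It induces a map of DG algebras
$$
T/(\mm,X_1)=k[X_2,X_3,\dots]\longrightarrow G/(\mm,Z_1)=k[Z_2,Z_3,\dots].
$$
On indecomposables this is the map \eqref{inj}. A map of connected free graded commutative $k$-algebras that is injective on indecomposables is injective, since the images of the variables form part of a set of free generators. The target has zero differential, so the source does too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{defect}]
Order the variables by degree. Let $x$ be a variable of degree $n\geq2$, and let $C$ be the subalgebra generated by the earlier variables. Assume that $C[x]$ has bounded homology, with top degree $h$. We claim that $C$ has bounded homology, that its top degree is
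$$
h+n-1\ \text{ if $n$ is even},\qquad h-n\ \text{ if $n$ is odd},
$$
and that its top homology is isomorphic to $H_h(C[x])$.

If $n$ is even, then $\partial/\partial x$ is a surjective chain map $C[x]\to C[x]$ of degree $-n$ with kernel $C$. We get exact sequences
$$
H_{i+1}(C[x])\to H_{i+1-n}(C[x])\to H_i(C)\to H_i(C[x]).
$$
The outer terms vanish for $i>h$, and the claim follows.

If $n$ is odd, then $C[x]$ is the mapping cone of multiplication by $y=\partial x$ on $C$. Since $(X_1)^{e_1+1}=0$, Lemma~\ref{nil} gives $y^N\in\mm^{N-e_1}C$ for all $N\geq e_1$.

Let $E$ be the Koszul complex on minimal generators of $\mm$. For $j\gg0$ the subcomplex with terms $\mm^{j-i}E_i$ is exact, by a lemma of Serre (see \cite[\S4.1]{Av1}). The quotient $\overline E$ is quasi-isomorphic to $E$ and is annihilated by $\mm^j$. Hence $y$ acts nilpotently on $\overline E\otimes_RC$.

The mapping cone of $y$ on this complex is $\overline E\otimes_RC[x]\simeq E\otimes_RC[x]$, which has bounded homology. So multiplication by $y$ is bijective on the homology of $\overline E\otimes_RC$ in large degrees. Being nilpotent as well, it forces this homology to vanish in large degrees. Thus $E\otimes_RC$ has bounded homology. Each $H_i(C)$ is finitely generated, so by Nakayama's Lemma $H_i(C)\neq0$ implies $H_i(E\otimes_RC)\neq0$. Therefore $C$ has bounded homology.

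If $h'$ is the top degree for $C$, the exact sequences
$$
H_i(C)\to H_i(C[x])\to H_{i-n}(C)\to H_{i-1}(C)
$$
show that $h=h'+n$ and that $H_h(C[x])\cong H_{h'}(C)$. This proves the claim.

We apply the claim repeatedly, starting from $T$, whose only homology is $S$ in degree 0. We find that every $T_n$ with $n\geq1$ has bounded homology, that $H_{t_1}(\KK)\cong S$, and that
\begin{equation}\label{tops}
t_1=t_2+e_2,\qquad t_{2i}-t_{2i+2}=(2i+1)(e_{2i+2}-e_{2i+1})\quad(i\geq1).
\end{equation}
By the depth sensitivity of the Koszul complex, $\grade I=e_1-t_1=e_1-e_2-t_2$. Since $t_{2i}=0$ for large $i$, we obtain
\begin{align*}
v-\grade I&=t_2-\sum_{i\geq1}\frac{t_{2i}-t_{2i+2}}{2i+1}\\
&=\sum_{i\geq1}\Bigl(\frac1{2i-1}-\frac1{2i+1}\Bigr)t_{2i},
\end{align*}
which is the asserted formula. The sum vanishes if and only if all the $t_{2i}$ do, that is, if and only if $I$ is a quasi-complete intersection.

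Finally, let $\pp\supset I$ be a prime. The number $-v$ is the Euler characteristic of the perfect complex $L_{S/R}$, so it is unchanged by localization. Since $H_{t_1}(\KK)_\pp\cong S_\pp\neq0$, depth sensitivity gives $\grade I_\pp=e_1-t_1=\grade I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b) and (c)]
By part (a) we may assume that $\chr k=0$.

(b) Let $\pp$ be the preimage of $\qq$ in $R$, and let $\ell$ be the residue field at $\qq$. A local ring with residue field $\ell$ is a complete intersection if and only if the Andr\'e-Quillen homology of $\ell$ over it vanishes in degrees $\geq3$. Consider the Jacobi-Zariski sequence of $R_\pp\to S_\qq\to\ell$. It shows that $\AQ_n(\ell|R_\pp;\ell)=0$ for $n\gg0$.

In characteristic 0 the dimensions of these spaces are the deviations of $R_\pp$. By Gulliksen's theorem \cite{Gu2}, $R_\pp$ is therefore a complete intersection. The same sequence now gives $\AQ_n(S_\qq|R_\pp;\ell)=0$ for $n\geq3$. Applying Theorem~\ref{defect} to $I_\pp$ and to $I$, we get $v=\grade I_\pp=\grade I$. So $I$ is a quasi-complete intersection.

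(c) We construct the minimal model over the graded ring, which we again call $R$. Each variable $x$ then has a positive internal degree $w(x)$. Taking Euler characteristics in each internal degree gives the identity of Hilbert series
$$
H_S(t)=H_R(t)\prod_{x\text{ odd}}(1-t^{w(x)})\Big/\prod_{x\text{ even}}(1-t^{w(x)}).
$$
Comparing the orders of the poles at $t=1$, we find $v=\dim R-\dim S$. As $R$ is Cohen-Macaulay, this number is $\grade I$. Theorem~\ref{defect} finishes the proof.
\end{proof}

\noindent{\bf Remark:} By Theorem~\ref{defect}, a counterexample in characteristic 0 would remain one after localization at a minimal prime of $I$. It would also produce a module of finite projective dimension over a complete intersection for which $\Tor$ is not rigid.

To see this we use the generic construction of Kustin and \c{S}ega \cite{KS}. We may assume that $R$ is a quotient of a regular local ring $Q$. Since $0\leq\grade I=e_1-e_2-t_2$, we have $e_2\leq e_1$. Hence
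$$
R'=Q[[u_i,w_{ij}]]\Big/\Bigl(\sum_{i=1}^{e_1} w_{ij}u_i\ :\ 1\leq j\leq e_2\Bigr)
$$
is a complete intersection. After completing $R$, map $R'$ onto it by sending the $u_i$ to the generators of $I$ and the $w_{ij}$ to the coefficients of the cycles $\partial X_2$. Tate's resolution in case *) gives $\Tor^{R'}_*(R,R'/(u))=H_*(T_2)$. This is bounded and $R'/(u)$ is regular, so $R$ has finite projective dimension over $R'$. But $H_1(T_2)=0$, while some higher homology of $T_2$ would be nonzero.

\section{Arbitrary homomorphisms and Tate resolutions}\label{consequences}

\begin{proof}[Proof of Corollary~\ref{global}]
Suppose that $\AQ_n(S|R;-)=0$ for $n\gg0$. Call a prime $\qq$ of $S$ \emph{good} if $\AQ_n(S|R;k(\qq))=0$ for all $n\geq3$.

It suffices to show that every prime is good. Indeed, if $m$ is the largest integer with $\AQ_m(S|R;-)\neq0$, then this functor is left exact and commutes with filtered colimits. It is therefore nonzero on some $S/\qq$, and hence on $k(\qq)$.

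Fix $\qq$, and let $\pp$ be its contraction to $R$. By \cite{AFH} the map from $R_\pp$ to the completion $S'$ of $S_\qq$ factors through local maps
$$
R_\pp\to R'\to S',
$$
where the first is flat with regular closed fiber and the second is surjective. We have $\AQ_n(R'|R;k(\qq))=0$ for $n\geq2$, and $\AQ_n(S'|S;k(\qq))=0$ for all $n$. The Jacobi-Zariski sequences give
$$
\AQ_n(S|R;k(\qq))\cong\AQ_n(S'|R';k(\qq))\qquad\text{for } n\geq3 .
$$
By Theorem~\ref{main}(a), every prime of positive residual characteristic is good. This proves (i).

If $R\to S$ is essentially of finite type, we may instead take $S'=S_\qq$ and $R'$ a localization of a polynomial ring over $R$. The displayed isomorphism then holds with coefficients in any $S_\qq$-module. By Theorem~\ref{main}(b), $\qq$ is good whenever $S_\qq$ is a complete intersection. So in cases (ii) and (iii) there is at least one good prime.

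Now let $\qq'\subset\qq$. If $\qq$ is good, then $L_{S'/R'}$ has a free resolution concentrated in degrees $\leq2$, so $\qq'$ is good. Conversely, suppose that $\qq'$ is good. If $\chr k(\qq)=0$ then $\qq$ is good by Theorem~\ref{defect}, and otherwise it is good by the above. Since $\Spec S$ is Noetherian and connected, any two primes are joined by a chain of inclusions. Thus all primes are good.
\end{proof}

Our next result extends Tate's theorem on the situation *) from regular sequences to quasi-complete intersections. It needs no hypothesis on the characteristic or on the rings.

\begin{corollary}\label{nested}
If $I\subset J$ are quasi-complete intersection ideals of a Noetherian local ring $R$, then $J/I$ is a quasi-complete intersection ideal of $R/I$.
\end{corollary}

\begin{proof}
By the Jacobi-Zariski sequence, the numbers $e_n$ of the map $R/I\to R/J$ vanish for $n\geq4$. If $\chr k>0$, apply Theorem~\ref{main}(a). If $\chr k=0$, then \eqref{tops} gives $0\leq t_2=-3e_3$, so $e_3=0$.
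\end{proof}

Finally we record the Tate resolution in all these cases. The map below is the one used in \cite{ES} for the situation *). The resulting complex was studied for quasi-complete intersections by Kustin and \c{S}ega \cite{KS}, and we give the short proof for completeness.

Choose cycles $z_1,\dots,z_c\in\KK_1$ whose classes minimally generate $H_1(\KK)$, and put $\alpha=z_1\wedge\cdots\wedge z_c$. The coordinates of $\alpha$ are the $c\times c$ minors of the matrix of the $z_j$. Using the self-duality of $\KK$, we identify $\FF^*$, up to a shift and signs, with $R[y_1,\dots,y_c]\otimes\KK$. Here the $y_j$ have degree $-2$, and the differential is $\partial+\sum_j y_j\otimes z_j$.

\begin{corollary}
Suppose that $\AQ_n(S|R;k)=0$ for $n\gg0$, and that one of the conditions of Theorem~\ref{main} holds. Then $\FF$ is a free resolution of $S$. Let $\phi:\FF\to\FF^*$ be zero on $\D_j(R^c)\otimes\KK$ for $j>0$, and multiplication by $1\otimes\alpha$ on $\KK$. Up to signs and a shift, $\phi$ is a map of complexes, and both its mapping cone and the dual of this cone are exact. Thus the cone is a Tate resolution of $S$ over $R$.
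\end{corollary}

\begin{proof}
By Theorem~\ref{main} and \cite{BMR}, $H_*(\KK)$ is the exterior algebra over $S$ on the classes of the $z_j$, and $\FF$ is a resolution. The element $\alpha$ is a cycle and $z_j\wedge\alpha=0$ for every $j$, so $\phi$ is a map of complexes.

Filter $\FF^*$ by degree in the $y_j$; this filtration is finite in each homological degree. The first page of the spectral sequence is $S[y_1,\dots,y_c]\otimes_SH_*(\KK)$ with differential $\sum_j y_j\otimes[z_j]$. This is a Koszul complex on the $y_j$, and its homology is the free $S$-module generated by $1\otimes[\alpha]$. Hence $\phi$ is a quasi-isomorphism. The dual map $\phi^*$ has the same form up to signs, so it is a quasi-isomorphism as well.
\end{proof}

\end{document}
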